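\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\ham}{\mathrm{Ham}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\gr}{\mathrm{Gr}}
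\newcommand{\abs}[1]{\lvert#1\rvert}

\title{A uniform Jordan theorem for Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite group of Hamiltonian diffeomorphisms of a closed connected symplectic $2n$-manifold has an abelian subgroup whose index is bounded in terms of $n$ alone. For a prime $p>n+1$, we show that every finite $p$-group of Hamiltonian diffeomorphisms is abelian and has a fixed point; this range of primes is sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and context}
This article uses families of spectra, controlled by holomorphic curves, to bound finite groups of Hamiltonian diffeomorphisms (cf.\ Theorem \ref{thm:main}). We first describe the two subjects involved. Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n\geq2$ and $\ham(M,\omega)$ is its group of Hamiltonian diffeomorphisms. Once a prime $p$ is fixed, we write
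\[
b(X)\equiv\dim H^*(X;\bbF_p).
\]

\subsubsection{Jordan's theorem}
A finite subgroup of $GL_n(\bbC)$ has an abelian subgroup whose index is bounded in terms of $n$. This theorem of Jordan has a non-linear version in algebraic geometry. Prokhorov--Shramov \cite{PS16}, together with Birkar \cite{Bir21}, proved it for birational automorphisms of rationally connected varieties, with a bound depending only on the dimension. For such a variety of dimension $n$, J.~Xu \cite{Xu20} deduced from a fixed point theorem of Haution \cite{Hau19} that finite $p$-groups of birational automorphisms are abelian once $p>n+1$.

Jordan's theorem is false for diffeomorphisms, already on $T^2\times S^2$, cf.\ \cite{CPS14}. Hamiltonian diffeomorphisms behave better. Mundet i Riera \cite{Mun18} proved that, for each $M$, there is a constant $J(M)$ such that every finite subgroup of $\ham(M,\omega)$ has an abelian subgroup of index at most $J(M)$ generated by at most $n$ elements. This is the closest earlier result. Its constant depends on the manifold, which leaves the following problem.

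\begin{ques}[Uniform Jordan problem]\label{ques:main}
Can $J(M)$ be chosen to depend only on the dimension of $M$?
\end{ques}

To our knowledge, this has remained open. The algebraic proofs rest on the boundedness of Fano varieties, for which there is no symplectic substitute. The corresponding statement for symplectomorphisms is false, since every finite group acts effectively and symplectically on some closed surface.

\subsubsection{Parameterized Floer homotopy}
Blakey--Bonciocat \cite{BB25} regard the Lagrangian Floer homotopy type as a family of spectra over a space of auxiliary data. They obtain lower bounds for degenerate intersections by asking whether this family factors through a point, and by answering the question twice: once globally, and once in terms of local contributions. They also suggest working over Morava $K$-theories of large height.

Our argument has a similar shape, though it uses none of their theorems. Our parameter space is the classifying space of a finite subgroup $G\subset\ham(M,\omega)$, and our family is the $\infty$-functor
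\begin{equation}\label{eq:family}
BG\to\mathrm{Mod}_{\bbK},\qquad *\mapsto\bbK\wedge M_+,
\end{equation}
where $\bbK$ is a Morava $K$-theory. The local contributions come from the isotropy strata. The global information comes from holomorphic sections of Hamiltonian fibrations. That tool originates with Seidel \cite{Sei97} and Lalonde--McDuff--Polterovich \cite{LMP99}, and Abouzaid--McLean--Smith \cite{AMS21} brought it into Morava $K$-theory. For versions over higher-dimensional bases, cf.\ \cite{LM03,BP24,BPX24}.

\subsubsection{A test case}
The following example shows what can go wrong.

\begin{example}\label{example:toy}
Let $G\cong(\bbZ/p)^2$ act on $\bbC P^{p-1}$, generated by the cyclic permutation of the coordinates and by $\mathrm{diag}(1,\zeta,\ldots,\zeta^{p-1})$, where $\zeta=e^{2\pi i/p}$. Each subgroup of order $p$ has $p=b(\bbC P^{p-1})$ fixed points, the largest number Smith theory allows. Nevertheless, $G$ has no fixed point.
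\end{example}

We will see that cyclic $p$-groups always have fixed sets of the largest possible size. We will also see that the loss of fixed points in Example \ref{example:toy} cannot occur in any smaller dimension.

\subsection{Main result}
We answer Question \ref{ques:main} affirmatively, with no hypothesis on $(M,\omega)$.

\begin{thm}\label{thm:main}
For every $n$, there is a constant $J(n)$ with the following property. If $(M,\omega)$ is any closed connected symplectic manifold of dimension $2n$, then every finite subgroup of $\ham(M,\omega)$ has an abelian subgroup of index at most $J(n)$ which is generated by at most $n$ elements.
\end{thm}

In particular, only finitely many non-abelian finite simple groups act effectively by Hamiltonian diffeomorphisms in a given dimension. For $p$-groups we prove more.

\begin{thm}\label{thm:pgroups}
Let $G\subset\ham(M,\omega)$ be a finite $p$-group.
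\begin{enumerate}
\item If $p>n+1$, then $b(M^G)=b(M)$. In particular, $G$ has a fixed point, is abelian, and is generated by at most $n$ elements.
\item For any $p$, there is an abelian subgroup of $G$ which fixes a point of $M$ and whose index is bounded in terms of $n$ alone.
\end{enumerate}
\end{thm}

\begin{rem}
The range in (1) is sharp. Suppose $p\leq n+1$. In $PU(p)$, the cyclic permutation and the diagonal matrices of order dividing $p^2$ generate a non-abelian $p$-group. It acts on $\bbC P^{p-1}\times(S^2)^{n+1-p}$ without a fixed point.
\end{rem}

The proof runs as follows. For a cyclic group $C$, we use a family of rational curves to connect the map $BC\to B\ham(M,\omega)$ to a constant map. Holomorphic sections over these curves show that \eqref{eq:family} factors through a point (cf.\ Proposition \ref{prop:constant}). If $C$ is a $p$-group, letting the height of $\bbK$ grow gives $b(M^C)=b(M)$ (cf.\ Corollary \ref{cor:cyclic}). For large $p$, a topological result proved in Appendix \ref{appendix} extends this equality to all $p$-groups. For small $p$, we instead sum it over the elements of an abelian subgroup to find a large isotropy group. A reduction theorem of Mundet i Riera--Turull \cite{MT15} then leads to arbitrary finite groups.

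\begin{rem}
The classification of finite simple groups enters through \cite{MT15}; Theorem \ref{thm:pgroups} is independent of it. We do not try to optimize the constants. We also do not prove that the abelian subgroup in Theorem \ref{thm:main} can be chosen to fix a point when several primes divide its order.
\end{rem}

\section{Abouzaid--McLean--Smith's virtual classes}
Fix a prime $p$ and a height $h\geq1$, and let $\bbK=K(h)$. This is a complex oriented associative ring spectrum whose coefficient ring is the graded field $\bbF_p[v_h^{\pm1}]$, with $\abs{v_h}=2p^h-2$. Dimensions of $\bbK$-homology groups are taken over this field. The cohomology of a moduli space is understood in the \v{C}ech sense.

\subsection{Closed targets}
For an almost complex manifold $(X,J)$ and $\beta\in H_2(X;\bbZ)$, let $\calM(X,J,\beta)$ be the space of genus $0$ stable $J$-holomorphic maps in the class $\beta$ with two marked points, in the Gromov topology. We denote by $\calM^\reg$ the open subset of embedded spheres whose linearized operator is surjective; it is a manifold.

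\begin{defin}
Suppose $\calM=\calM(X,J,\beta)$ is locally compact. A \emph{virtual integral} on $\calM$ is a $\bbK^*$-linear map $\bbK^*_c(\calM)\to\bbK^*$ whose composition with $\bbK^*_c(\calM^\reg)\to\bbK^*_c(\calM)$ is integration with respect to some $\bbK$-orientation of $\calM^\reg$.
\end{defin}

\begin{thm}[{\cite[Sections 4--6]{AMS21}; also cf.\ \cite{AMS23}}]\label{thm:ams}
If $W$ is a closed symplectic manifold and $J$ is a tame almost complex structure, then $\calM(W,J,\beta)$ carries a virtual integral.
\end{thm}

This is the only part of their theory that we use. They present the moduli space as the zero set of a section of a vector bundle over an orbifold, with $\bbK$-orientations, and integrate against the Thom class using Poincar\'e duality for orbifolds. Along $\calM^\reg$, there is no isotropy and the section is transverse, so this is ordinary integration.

\subsection{Open targets}
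Our target will be non-compact. The following lemma reduces that case to Theorem \ref{thm:ams}.

\begin{lem}\label{lem:open}
Let $X$ be a connected, relatively compact, open subset of a symplectic manifold $(X',\Omega)$, and let $J$ be a tame almost complex structure on $X'$. Then $\calM(X,J,\beta)$ is locally compact and carries a virtual integral.
\end{lem}

\begin{proof}
We may assume that $X'$ is a compact connected manifold with boundary which contains $\overline X$ in its interior. Tameness is an open condition, so after perturbing and rescaling we may assume that $\Omega$ is integral. Then $\Omega$ is the curvature form of a line bundle, and \cite{NR61} provides a map $f:X'\to\bbC P^a$ with $f^*\omega_{\mathrm{FS}}=\Omega$.

Let $w\in\widetilde{KU}{}^0(X')$ be the reduced class of $TX'-f^*T\bbC P^a$. Since $\widetilde{KU}{}^0(X')$ is a nilpotent ideal, the equation
\[
\bar v=w+2v\bar v
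\]
can be solved by iteration; the bar denotes complex conjugation. For $k$ and $N-k$ large, choose embeddings $\gamma_+:X'\to\gr(k,N+1)$ and $\gamma_-:X'\to\gr(k,N)$ under which the tautological bundles pull back to the classes $k+v$ and $k-v$, respectively. The reduced class of $\gamma_+^*T\gr(k,N+1)\oplus\gamma_-^*T\gr(k,N)$ is
\[
\big((N+1-k)\bar v-kv-v\bar v\big)+\big(-(N-k)\bar v+kv-v\bar v\big)=w.
\]
Hence the embedding
\[
\iota=(f,\gamma_+,\gamma_-):X'\to W\equiv\bbC P^a\times\gr(k,N+1)\times\gr(k,N)
\]
satisfies $\iota^*TW\cong TX'$ stably.

Give the two Grassmannians K\"ahler forms so small that the product form on $W$ pulls back to a form taming $J$. The symplectic normal bundle of $\iota$ is stably trivial and of large rank, hence trivial. By the symplectic neighborhood theorem, the product of a neighborhood of $\overline X$ with a small ball embeds symplectically in $W$ as an open set. So there is a tame almost complex structure $J_W$ on $W$ which equals $J\oplus i$ on $X\times B$, where $B$ is a slightly smaller open ball.

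Holomorphic spheres in $B$ are constant. Therefore $\calM(X,J,\beta)\times B$ is an open subset of the compact space $\calM(W,J_W,\iota_*\beta)$, and regular curves in $X$ remain regular in $W$. We define the required integral by multiplying with the generator of $\bbK_c^*(B)$, extending by zero, and applying Theorem \ref{thm:ams}.
\end{proof}

\section{The family over a cyclic group}
Let $C\subset\ham(M,\omega)$ be a finite cyclic group, which we identify with a group of roots of unity. We write $M_{hC}$ for the Borel construction.

\subsection{A parameter space of rational curves}\label{subsec:curves}
Let $\Delta\subset\bbC$ be the open unit disk, and consider the smooth complex surface
\[
Y\equiv\big\{(t,x,y)\in\Delta\times\bbP^1\times\bbP^1:xy=t\big\},
\]
where the equation is read in homogeneous coordinates. Its fiber over $t\neq0$ is a sphere, and its fiber over $0$ is $\{x=0\}\cup\{y=0\}$. The group $C$ acts by $\zeta(t,x,y)=(\zeta t,\zeta x,y)$. For $N\geq2$, let $U=\bbC^N\setminus\{0\}$ with the free scalar action of $C$. We obtain a proper holomorphic map of K\"ahler manifolds
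\[
\calY\equiv(U\times Y)/C\to Z\equiv(U\times\Delta)/C.
\]
It has two disjoint sections, $\Sigma_0=\{x=\infty\}$ and $\Sigma_1=\{y=\infty\}$. In a nodal fiber, one component meets $\Sigma_0$ and the other meets $\Sigma_1$.

\begin{lem}\label{lem:bundle}
There is a Hamiltonian fibration $P\to\calY$ with fiber $M$ such that:
\begin{enumerate}
\item $P\vert_{\Sigma_0}\cong(U\times\Delta\times M)/C$;
\item $P\vert_{\Sigma_1}$ is trivial;
\item $P$ is trivial over a smooth fiber of $\calY\to Z$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct a map $\calY\to B\ham(M,\omega)$. The regions $\calY_0=\{\abs x\geq1\}$ and $\calY_1=\{\abs y\geq1\}$ are disjoint disk bundles over $Z$.

On $\calY_0$, begin with the composition $\calY_0\to BC\to B\ham(M,\omega)$, where the first map classifies the covering $U\times Y\to\calY$. Over $\partial\calY_0=\{\abs x=1\}$, the coordinate $x$ exhibits this covering as a pullback of $S^1\to S^1/C$. So the restriction of our map to $\partial\calY_0$ factors, up to homotopy, through a circle. Since $\ham(M,\omega)$ is path connected, its classifying space is simply connected. We may therefore deform the map on $\calY_0$ so that it sends $\partial\calY_0$ to the basepoint.

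Send the complement of $\calY_0\cup\calY_1$ to the basepoint. On $\calY_1$, use a map which depends only on the $C$-invariant coordinate $y$ and sends $\{\abs y=1\}$ to the basepoint. Such a map can represent any element of $\pi_2B\ham(M,\omega)$. We choose the element which cancels the contribution of $\calY_0$ to a smooth fiber. The three properties follow.
\end{proof}

We may take $P$ to be smooth, with a closed $2$-form $\tau$ which extends the symplectic forms of the fibers, cf.\ \cite[Subsections 1.1, 2.1]{LM03}. Let $Z^\circ\subset Z$ be the image of $\{1<\abs w<2\}\times\{\abs t<1/2\}$, and let $X\subset P$ be its preimage. Choose a small ball $D\subset Z^\circ$ whose closure avoids $\{t=0\}$. By (3), we may identify the part of $X$ over $D$ with $D\times\bbP^1\times M$.

Choose an almost complex structure $J$ on $P$ such that $P\to\calY$ is holomorphic, $J$ is compatible with $\tau$ on each fiber, and $J$ is a product on $D\times\bbP^1\times M$. Near $\overline X$, it is tamed by the sum of $\tau$ and a large multiple of the K\"ahler form of $\calY$. Thus Lemma \ref{lem:open} applies to $X$.

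\subsection{Constancy of the family}

\begin{prop}\label{prop:constant}
The map $\bbK_*(M)\to\bbK_*(M_{hC})$ is injective. Consequently, the family \eqref{eq:family} over $BC$ factors through a point.
\end{prop}

\begin{proof}
Fix $z_0\in D$. Let $\beta\in H_2(X;\bbZ)$ be the class of $\{z_0\}\times\bbP^1\times\{\mathrm{pt}\}$, and let $\calM=\calM(X,J,\beta)$, with evaluation maps $\ev_0,\ev_1:\calM\to X$. We begin with two observations.

First, $Z$ is covered by an open subset of $\bbC^{N+1}$, so every element of $\calM$ lies over a single point of $Z^\circ$. Since $X\to Z^\circ$ is proper, Gromov compactness implies that $\ev_0$ is proper.

Second, consider an element of $\calM$ lying over a point of $D$. It is a stable map $(u_1,u_2)$ to $\bbP^1\times M$. Its intersection number with $P\vert_{\Sigma_1}$ is $1$, so $u_1$ has degree $1$. Its $\tau$-area equals that of a constant section, so $u_2$ has zero $\omega$-area and is constant. If its marked points lie over distinct points of $\bbP^1$, it is therefore an embedded sphere. Its linearized operator is then the standard one on $T\bbP^1$ plus a trivial bundle, so it belongs to $\calM^\reg$.

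Let $i:M\to X$ be the inclusion of the fiber over the point of $\Sigma_0$ above $z_0$. Let $j:Z^\circ\times M\to X$ be the proper embedding of the part of $X$ over $\Sigma_1$, trivialized using Lemma \ref{lem:bundle}(2) so as to agree with the previous trivialization at $z_0$. For $a,a'\in\bbK^*(M)$, the Gysin maps give classes $i_!a\in\bbK^*_c(X)$ and $j_!(1\times a')\in\bbK^*(X)$. By the first observation, we may form
\begin{equation}\label{eq:class}
\ev_0^*(i_!a)\cdot\ev_1^*\big(j_!(1\times a')\big)\in\bbK_c^*(\calM).
\end{equation}
This class is supported on the set of curves whose marked points lie in the images of $i$ and $j$, respectively. By the second observation, that set is a copy of $M$, lies in $\calM^\reg$, and is cut out transversely. Hence \eqref{eq:class} is the extension by zero of the Gysin image of $aa'$ under $M\to\calM^\reg$. Its virtual integral is $\int_Maa'$, taken with respect to some $\bbK$-orientation of $M$.

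If $i_!a=0$, then $\int_Maa'=0$ for all $a'$, and so $a=0$ by Poincar\'e duality over the graded field $\bbK^*$. Thus $i_!$ is injective; equivalently, $i_*:\bbK_*(M)\to\bbK_*(X)$ is injective. Now, $i$ factors through the part of $X$ over $\Sigma_0$, which is homotopy equivalent to $(S^{2N-1}\times M)/C$. Therefore $\bbK_*(M)\to\bbK_*\big((S^{2N-1}\times M)/C\big)$ is injective. Letting $N\to\infty$ proves the first assertion.

Since all $\bbK$-modules are free, the map $\bbK\wedge M_+\to\bbK\wedge(M_{hC})_+$ has a retraction. Its target is the colimit of \eqref{eq:family}. The retraction is thus adjoint to a map from \eqref{eq:family} to a constant family, and this map is an equivalence on the fiber.
\end{proof}

We now compare this global statement with the contributions of the isotropy strata.

\begin{cor}\label{cor:cyclic}
If $C\subset\ham(M,\omega)$ is a cyclic $p$-group, then $b(M^C)=b(M)$.
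\end{cor}

\begin{proof}
Take $h$ so large that $2p^h-2>2n$. The Atiyah--Hirzebruch spectral sequence gives $\dim\bbK_*(M)=b(M)$ and $\dim\bbK_*(M^C)=b(M^C)$. Recall that $\dim\bbK_*(BC')=\abs{C'}^h$ for every cyclic $p$-group $C'$. By Proposition \ref{prop:constant} and the K\"unneth formula,
\[
\dim\bbK_*(M_{hC})=\abs C^hb(M),\qquad\dim\bbK_*\big((M^C)_{hC}\big)=\abs C^hb(M^C).
\]
Choose an equivariant triangulation of $M$, and let $\nu$ be the number of orbits of cells outside $M^C$. Each has isotropy of order at most $\abs C/p$. So the two dimensions above differ by at most $\nu(\abs C/p)^h$, i.e.,
\[
\abs{b(M)-b(M^C)}\leq\nu p^{-h}.
\]
The corollary follows by letting $h\to\infty$.
\end{proof}

\begin{rem}
Corollary \ref{cor:cyclic} is what Smith's inequality and Morse--Bott Floer theory over $\bbF_p$ together predict, and we do not claim the statement as new. Closely related results were proved by Atallah--Shelukhin \cite{AS23} under monotonicity assumptions; cf.\ \cite{BSWX26} for mod $p$ Floer theory on general closed symplectic manifolds.
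\end{rem}

\section{Proof of main result}
\subsection{Preliminary considerations}
A finite subgroup $G\subset\ham(M,\omega)$ acts trivially on the cohomology of $M$, with any coefficients. It also preserves a compatible almost complex structure. Hence fixed sets of subgroups are closed almost complex submanifolds, and each isotropy group $G_x$ embeds in $U(n)$. In particular, an abelian subgroup with a fixed point is generated by at most $n$ elements. From now on, \emph{bounded} means bounded in terms of $n$ alone.

For an elementary abelian $p$-group $E$ with $p$ odd, we write $\sfA=H^*(BE;\bbF_p)$. Let $\frakn\subset\sfA$ be the ideal generated by $\sfA^1$, and let $\sfS\subset\sfA$ be the polynomial algebra generated by the Bocksteins of $\sfA^1$, so that $\sfA=\sfS\oplus\frakn$. We use the following standard facts about smooth actions on a closed manifold $X$, cf.\ \cite{AP93}.
\begin{itemize}
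\item (Smith, Borel.) If $C$ has order $p$, then $b(X^C)\leq b(X)$. Equality holds if and only if $C$ acts trivially on $H^*(X;\bbF_p)$ and the Borel spectral sequence degenerates.
\item (Localization.) The map $H_E^*(X;\bbF_p)\to H^*(X^E;\bbF_p)\otimes\sfA$ becomes an isomorphism after inverting the non-zero homogeneous elements of $\sfS$.
\end{itemize}

\begin{lem}\label{lem:weights}
Let $G\subset\ham(M,\omega)$ be finite. Suppose $G$ normalizes a finite abelian subgroup $A\subset\ham(M,\omega)$ and preserves a non-empty connected submanifold $F\subset M^A$. Then the image of $G$ in $\aut(A)$ has order at most $n!$.
\end{lem}

\begin{proof}
Use an almost complex structure which is invariant under the finite group $AG$. The representation of $A$ on $T_xM$ is faithful, and its isomorphism class is independent of $x\in F$. So conjugation by $G$ permutes the at most $n$ characters which occur in it. An automorphism fixing all of these characters is trivial.
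\end{proof}

\subsection{Large primes}

\begin{proof}[Proof of Theorem \ref{thm:pgroups}(1)]
We prove that $b(M^G)=b(M)$ by induction on $\abs G$. If $G$ is cyclic, this is Corollary \ref{cor:cyclic}. Otherwise, $G$ has a normal subgroup $G'$ with $E\equiv G/G'\cong(\bbZ/p)^2$. Let $X=M^{G'}$. For every subgroup $C\subset E$ of order $p$, the inductive hypothesis gives
\[
b(X^C)=b(M)=b(X).
\]
Hence $E$ acts trivially on $H^*(X;\bbF_p)$. In particular, it preserves each component $X_0$ of $X$, and Smith's inequality forces $b(X_0^C)=b(X_0)$. Since $\dim X_0\leq2n\leq2p-4$, Theorem \ref{thm:appendix} gives $b(X_0^E)=b(X_0)$. Summing over the components completes the induction.

Thus $G$ has a fixed point and embeds in $U(n)$. Its irreducible representations have dimension a power of $p$, and $p>n$, so $G$ is diagonalizable.
\end{proof}

\begin{lem}\label{lem:automizer}
Suppose $p>n+1$. Let $E\subset\ham(M,\omega)$ be a finite elementary abelian $p$-group, normalized by a finite subgroup $Q\subset\ham(M,\omega)$ of order prime to $p$. Then the image of $Q$ in $\aut(E)$ has order at most $n!\binom{2n}{n}^2$.
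\end{lem}

\begin{proof}
We know that $E$ has rank at most $n$ and that $b(M^E)=b(M)$. By localization, the second page of the Borel spectral sequence has the same $\sfS$-rank as its abutment. That page is free over $\sfS$, so a first non-zero differential would lower the rank. Hence the spectral sequence degenerates.

The group $Q$ acts on $H_E^*(M;\bbF_p)$, and it acts trivially on $H^*(M;\bbF_p)$. By averaging, we can lift a homogeneous basis of $H^*(M;\bbF_p)$ to $Q$-invariant classes $a_1,\ldots,a_k$. These form a basis of $H_E^*(M;\bbF_p)$ over $\sfA$.

For a component $F$ of $M^E$, let $\rho_F:H_E^*(M;\bbF_p)\to\sfA/\frakn=\sfS$ be induced by restriction to a point of $F$. It is determined by the vector
\[
v_F\equiv\big(\rho_F(a_1),\ldots,\rho_F(a_k)\big)\in(\sfS_{\leq n})^k,
\]
where $\sfS_{\leq n}$ denotes the polynomials of degree at most $n$. By localization, there is a class on which $\rho_F$ is non-zero and every other $\rho_{F'}$ vanishes. So the vectors $v_F$ are linearly independent over $\bbF_p$.

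On the other hand, $v_{gF}=gv_F$ for $g\in Q$, where $g$ acts on each coordinate through $\mathrm{End}(\sfS_{\leq n})$. The $Q$-orbit of $F$ therefore has at most $(\dim\sfS_{\leq n})^2\leq\binom{2n}{n}^2$ elements. We conclude by applying Lemma \ref{lem:weights} to the stabilizer of $F$.
\end{proof}

\subsection{Small primes}
We first bound ranks, using an argument of Browder \cite{Bro83}. Put $R\equiv2n+n(2n+1)$.

\begin{lem}\label{lem:rank}
A finite abelian $p$-subgroup of $\ham(M,\omega)$ is generated by at most $R$ elements.
\end{lem}

\begin{proof}
It suffices to treat an elementary abelian group $E$. Consider the equivariant Tate cohomology $\widehat H^*_E(M;\bbZ)$. Isotropy groups have order at most $p^n$, so the filtration by skeleta shows that it is annihilated by $p^{n(2n+1)}$.

Now use the spectral sequence with second page $\widehat H^i\big(E;H^j(M;\bbZ)\big)$. The term $(0,0)$ is $\bbZ/\abs E$. It supports no differential, and it receives $2n$ of them, from subquotients of the groups $H_j\big(E;H^j(M;\bbZ)\big)$ with $1\leq j\leq2n$. These groups are annihilated by $p$, because the coefficients are trivial modules. Hence $\widehat H_E^0(M;\bbZ)$ has an element of order at least $\abs E/p^{2n}$, and so $\abs E\leq p^R$.
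\end{proof}

\begin{lem}\label{lem:count}
For every finite abelian $p$-group $A\subset\ham(M,\omega)$, there is a point $x\in M$ with $[A:A_x]\leq(1+p^R)^n$.
\end{lem}

\begin{proof}
For a submanifold $F$, let $A_F\subset A$ be the subgroup which preserves $F$, and let $N_F\subset A_F$ be the subgroup which fixes it pointwise. Set $\calF_0=\{M\}$. Let $\calF_{i+1}$ consist of the components of the sets $F^C$, where $F\in\calF_i$ and $C\subset A_F/N_F$ has order $p$.

Members of $\calF_i$ have codimension at least $2i$, so $\calF_i$ is empty for $i>n$. For each $F$ there are at most $p^R$ choices of $C$. Writing $\calF=\bigcup_i\calF_i$, Smith's inequality gives
\begin{equation}\label{eq:strata}
\sum_{F\in\calF}b(F)\leq\sum_{i=0}^np^{Ri}b(M)\leq(1+p^R)^nb(M).
\end{equation}

We claim that, for $a\in A$, every component $F'$ of $M^a$ belongs to $\calF$. Choose an $a$-invariant $F\in\calF$ which contains $F'$ and has the least possible dimension. If $a$ acted non-trivially on $F$, then some power of $a$ would generate a subgroup $C\subset A_F/N_F$ of order $p$. The component of $F^C$ containing $F'$ would be $a$-invariant and of smaller dimension. So $a$ fixes $F$ pointwise, and $F=F'$.

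By Corollary \ref{cor:cyclic} and the claim,
\[
\abs A\,b(M)=\sum_{a\in A}b(M^a)\leq\sum_{F\in\calF}\abs{N_F}\,b(F).
\]
Comparing with \eqref{eq:strata}, we find an $F$ with $[A:N_F]\leq(1+p^R)^n$. Any $x\in F$ will do.
\end{proof}

To pass to non-abelian groups, we keep track of Loewy lengths, in the spirit of Carlsson \cite{Car83}. Suppose a finite $p$-group $G$ acts on a closed manifold $X$ of dimension at most $2n$. Let $\ell_G(X)$ be the least $\ell$ such that the $\ell$-th power of the augmentation ideal of $\bbF_p[G]$ annihilates $H^*(X;\bbF_p)$.

\begin{lem}\label{lem:loewy}
\begin{enumerate}
\item If $z$ is a diffeomorphism of $X$ of order $p$ which commutes with $G$, then $\ell_G(X^z)\leq(2n+1)\ell_G(X)$.
\item Each $G$-orbit in $\pi_0X$ has at most $p^{\ell_G(X)}$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $d>2n$, there are $G$-equivariant isomorphisms
\[
H^d_{\langle z\rangle}(X;\bbF_p)\cong H^d_{\langle z\rangle}(X^z;\bbF_p)\cong H^*(X^z;\bbF_p).
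\]
The Borel spectral sequence filters the left side in $2n+1$ steps. By the periodic resolution for $\langle z\rangle$, each graded piece is a subquotient of some $H^j(X;\bbF_p)$ as a $G$-module.

(2) Let $H$ be the stabilizer of a component. Choose a chain $H=H_0\lhd H_1\lhd\cdots\lhd H_r=G$ with quotients of order $p$, and choose $g_i\in H_i\setminus H_{i-1}$. In $\bbF_p[G/H]\subset H^0(X;\bbF_p)$, the element $(g_r-1)^{p-1}\cdots(g_1-1)^{p-1}$ sends the trivial coset to the sum of all cosets. This is non-zero, so $r<\ell_G(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pgroups}(2)]
By part (1), we may assume that $p\leq n+1$, so that $p$ is bounded. Let $A$ be a maximal abelian normal subgroup of $G$. Since $G$ is a $p$-group, $A$ is its own centralizer. By Lemma \ref{lem:count}, there is a point $x$ for which $[A:A_x]$ is bounded.

We construct subgroups $G=G_0\supset G_1\supset\cdots$ and closed connected almost complex submanifolds $M=F_0\supset F_1\supset\cdots$ through $x$. They will have the following properties: $G_i$ preserves $F_i$, and both $[G:G_i]$ and $\ell_{G_i}(F_i)$ are bounded. This holds for $i=0$, since $\ell_G(M)=1$.

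Given $(G_i,F_i)$, put $A_i=A\cap G_i$, and let $N_i\subset A_i$ be the subgroup which fixes $F_i$ pointwise. Both are normal in $G_i$. If $N_i=(A_i)_x$, we stop. Otherwise, choose $z\in(A_i)_x/N_i$ of order $p$. The group $A_i/N_i$ has at most $p^R$ elements of order $p$. Hence the subgroup $G_i'\subset G_i$ which fixes $z$ under conjugation has index at most $p^R$. Let $F_{i+1}$ be the component of $F_i^z$ through $x$, and let $G_{i+1}$ be its stabilizer in $G_i'$. Lemma \ref{lem:loewy} gives the required bounds.

The dimension drops by at least $2$ at each step, so we stop at some $i\leq n$. The group $N\equiv N_i=A_x\cap G_i$ is abelian, fixes $x$, and has bounded index $m$ in $A$. By Lemma \ref{lem:weights}, applied to $G_i$, $N$ and $F_i$, the centralizer $Z_G(N)$ has bounded index in $G$.

Finally, conjugation by an element of $Z_G(N)$ sends each $a\in A$ to an element of $A$ with the same $m$-th power. There are at most $m^R$ such elements, and $A$ has at most $R$ generators. Since $A$ is its own centralizer, $[Z_G(N):A]\leq m^{R^2}$. Therefore $N$ has bounded index in $G$.
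\end{proof}

\subsection{Arbitrary finite groups}
Say that a class of finite groups has property $\mathcal J(d)$ if there is a constant $c$ such that each of its members has an abelian subgroup of index at most $c$ generated by at most $d$ elements. As in \cite{Mun18}, we use the following reduction.

\begin{thm}[Mundet i Riera--Turull \cite{MT15}]\label{thm:mt}
Let $\mathcal G$ be a class of finite groups which is closed under taking subgroups. Let $\mathcal T\subset\mathcal G$ consist of the groups of the form $PQ$, where, for some primes $p$ and $q$, $P$ is a normal Sylow $p$-subgroup and $Q$ is a Sylow $q$-subgroup. If $\mathcal T$ has property $\mathcal J(d)$, then so does $\mathcal G$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal G$ be the class of all finite groups which embed in $\ham(M,\omega)$ for some closed connected $(M,\omega)$ of dimension $2n$. We verify the hypothesis of Theorem \ref{thm:mt} with $d=n$.

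Consider $PQ\in\mathcal T$. By Theorem \ref{thm:pgroups}(2), there are abelian subgroups $P_0\subset P$ and $Q_0\subset Q$ of bounded index, each generated by at most $n$ elements. If $p=q$, we are done, so assume $p\neq q$.

By the Chermak--Delgado theorem \cite[Theorem 1.41]{Isa08}, $P$ has a characteristic abelian subgroup $A$ of index at most $[P:P_0]^2$. Let $E\subset A$ be the subgroup of elements of order dividing $p$. Both are normalized by $Q$. The image of $Q$ in $\aut(E)$ has bounded order: this follows from Lemma \ref{lem:automizer} if $p>n+1$, and from Lemma \ref{lem:rank} if $p\leq n+1$. So the subgroup $Q_1\subset Q_0$ which centralizes $E$ has bounded index in $Q$.

An automorphism of $A$ which has order prime to $p$ and fixes $E$ pointwise is trivial, cf.\ \cite[Corollary 4.35]{Isa08}. Hence $Q_1$ centralizes $A$, and $(A\cap P_0)\times Q_1$ is an abelian subgroup of bounded index in $PQ$. Its two factors have coprime orders and at most $n$ generators each, so it has at most $n$ generators.
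\end{proof}

\appendix
\section{Actions of $(\bbZ/p)^2$ in low dimensions}\label{appendix}
This appendix involves no symplectic geometry. Let $p$ be an odd prime, $k=\bbF_p$, and $E=(\bbZ/p)^2$.

\begin{thm}\label{thm:appendix}
Let $E$ act smoothly on a closed connected orientable manifold $X$ of dimension at most $2p-4$. If $b(X^C)=b(X)$ for every subgroup $C$ of order $p$, then $b(X^E)=b(X)$.
\end{thm}

The idea is that the higher products on the cohomology of $E$ have too many inputs to act on the cohomology of $X$. We use the standard formalism of minimal models and twisted complexes, cf.\ \cite[Chapter I]{Sei08}. Signs play no role and are suppressed.

Write $k[E]=k[x_1,x_2]/(x_1^p,x_2^p)$, where $x_i=g_i-1$ for generators $g_i$ of $E$. The degrees in $x_1$ and $x_2$ define a $\bbZ^2$-grading, which we call the \emph{weight}. The normalized cochain algebra of $E$ is the dual of the reduced bar construction, so it inherits this grading. In its cohomology
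\[
\sfA=\Lambda[e_1,e_2]\otimes k[u_1,u_2],
\]
the class $e_i$ has $i$-th weight $1$, the class $u_i$ has $i$-th weight $p$, and their other weights are $0$. We have $\frakn=(e_1,e_2)$ and $\sfS=k[u_1,u_2]$.

Homological perturbation, using a homogeneous contraction, gives $\sfA$ a strictly unital minimal $A_\infty$-structure whose operations $m_j$ preserve the weight. The same applies to $\sfA_C=\Lambda[e]\otimes k[u]$ for each subgroup $C$ of order $p$. The inclusion $k[C]\to k[E]$ respects the powers of the augmentation ideals. Hence restriction of cochains induces an $A_\infty$-morphism $f=(f_j):\sfA\to\sfA_C$ which does not increase the total weight, and $f_1$ is the usual restriction map.

Call a bounded complex $V$ of finitely generated $k[E]$-modules \emph{admissible} if $E$ acts trivially on $H\equiv H^*(V)$ and, for each subgroup $C$ of order $p$, the spectral sequence $H\otimes\sfA_C\Rightarrow H^*(C;V)$ degenerates. Its \emph{width} is the difference between the largest and smallest degrees occurring in $H$.

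By truncation, an admissible complex is an iterated extension of shifts of the trivial module. It is therefore represented by a twisted complex $(H,\delta)$ over $\sfA$, where
\[
\delta=\sum_{r\geq1}\delta_r,\qquad\delta_r\in\bigoplus_q\mathrm{Hom}(H^q,H^{q-r})\otimes\sfA^{r+1}.
\]
We call $r$ the \emph{length} of $\delta_r$. Any expression in components of $\delta$ whose lengths add up to more than the width is zero. The hypercohomology $H^*(E;V)$ is the cohomology of $H\otimes\sfA$, with differential and $\sfA$-action induced by
\begin{equation}\label{eq:twisted}
d\xi=\sum_{j\geq1}m_{j+1}(\delta,\ldots,\delta,\xi),\qquad\xi\cdot a=\sum_{j\geq0}m_{j+2}(\delta,\ldots,\delta,\xi,a).
\end{equation}
The restriction of $V$ to $C$ is represented by $(H,f_*\delta)$, where $f_*\delta=\sum_jf_j(\delta,\ldots,\delta)$.

\begin{lem}\label{lem:nilpotent}
If $V$ is admissible of width at most $2p-4$, then every matrix entry of $\delta$ lies in $\frakn$.
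\end{lem}

\begin{proof}
By admissibility and a dimension count, the differential on $H\otimes\sfA_C$ vanishes. Applying it to $H\otimes1$ and using strict unitality, we get $f_*\delta=0$.

We argue by induction on the length $r\leq2p-4$. For even $r$ there is nothing to prove, since $\sfA^{r+1}\subset\frakn$. Let $r$ be odd. Apart from $f_1(\delta_r)$, the entries of the length $r$ part of $f_*\delta$ are combinations of terms $f_j(a_1,\ldots,a_j)$ with $j\geq2$. By induction, we may take the $a_i$ to be monomials in $\frakn$. They have degree at least $2$, and $\sum_i(\deg a_i-1)=r$.

Let $s$ be the number of the $a_i$ which are divisible by $e_1e_2$, and let $t$ be their total degree in $u_1,u_2$. Then $r=s+2t$, so $s\geq1$. Each remaining $a_i$ contains some $u_1$ or $u_2$, so $t\geq j-s$. If $f_j(a_1,\ldots,a_j)$ were a non-zero multiple of $u^{(r+1)/2}$, then comparing total weights would give
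\[
p(r+1)/2\leq j+s+pt,\qquad\text{i.e.,}\qquad p(s+1)\leq2j+2s.
\]
It would follow that
\[
r\geq2j-s\geq(p-3)s+p\geq2p-3,
\]
which is a contradiction.

Hence $f_1(\delta_r)=0$ for every $C$. The $\sfS$-component of an entry of $\delta_r$ is thus a binary form of degree $(r+1)/2<p$ which vanishes at all $p+1$ points of $\bbP^1(\bbF_p)$. So it is zero.
\end{proof}

\begin{lem}\label{lem:strict}
Let $V$ be admissible. If its width is at most $2p-4$, then $d\xi=m_2(\delta,\xi)$. If its width is at most $2p-6$, then also $\xi\cdot a=m_2(\xi,a)$.
\end{lem}

\begin{proof}
Suppose that $m_N$, with $N\geq3$, is non-zero on a tuple of monomials. A monomial in $\sfA$ is determined by its weight, so the output is a multiple of a single monomial. Since the $i$-th weight is preserved, there is an integer $\lambda_i$ such that the output has $\lambda_i$ more factors $u_i$, and $p\lambda_i$ fewer factors $e_i$, than the inputs have together. The output contains $e_i$ at most once, so $\lambda_i\geq0$. As $m_N$ has degree $2-N$, we obtain
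\[
N=2+(\lambda_1+\lambda_2)(p-2).
\]

In \eqref{eq:twisted}, the number $j$ of inputs taken from $\delta$ is $N-1$ for the differential and $N-2$ for the action. There are two cases.
\begin{itemize}
\item Suppose $\lambda_1+\lambda_2\geq2$. Then $N\geq2p-2$. The total length is at least $j$, hence at least $2p-3$ for the differential and at least $2p-4$ for the action.
\item Suppose $\lambda_1+\lambda_2=1$, say $\lambda_2=0$. Then $N=p$, and at most one input contains $e_2$. By Lemma \ref{lem:nilpotent}, the entries of $\delta_1$ are multiples of $e_1e_2$, so at most one input has length $1$. The total length is at least $2j-1$, hence at least $2p-3$ for the differential and at least $2p-5$ for the action.
\end{itemize}
In every case, the total length exceeds the assumed width.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:appendix}]
We may assume that $m\equiv\dim X>0$. Let $V$ be the cochain complex of an equivariant triangulation of $X$. It is admissible by the Smith--Borel criterion, and it has width $m\leq2p-4$.

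We first find a fixed point. By the two lemmas, every boundary in $H\otimes\sfA$ lies in $H\otimes\frakn$. Hence no non-zero element of $H^0\otimes\sfS$ is a boundary, i.e., $\sfS\to H_E^*(X;k)$ is injective. By localization, there is a point $x\in X^E$.

Restriction to $x$ splits the unit $k\to V$. Moreover, the map $C^*(X,X\setminus\{x\};k)\to V$ splits the projection of $V$ onto its top cohomology. So, in the derived category of $k[E]$,
\[
V\cong k\oplus V'\oplus k[-m],
\]
where $V'$ is admissible and has cohomology only in degrees $1,\ldots,m-1$. Its width is at most $2p-6$.

Let $\sfA'$ be obtained from $\sfA$ by inverting the non-zero homogeneous elements of $\sfS$. It is a graded local ring with maximal ideal $\frakn\sfA'$. By Lemma \ref{lem:strict}, the localization of $H^*(E;V')$ is, as an $\sfA'$-module, the cohomology of the differential graded module
\[
L\equiv H^*(V')\otimes\sfA'.
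\]
This module is semi-free, because $\delta$ strictly lowers the degree in $H^*(V')$. Its differential vanishes modulo $\frakn$, by Lemma \ref{lem:nilpotent}.

By localization, $H^*(L)$ is a direct summand of $H^*(X^E;k)\otimes\sfA'$ with a complement that is free of rank $2$. It is therefore free, of rank $b(X^E)-2$. Choosing cycles which represent a basis gives a quasi-isomorphism $H^*(L)\to L$ of semi-free modules. Such a map is a homotopy equivalence, so it remains one modulo $\frakn$. Both differentials vanish modulo $\frakn$, and hence the two ranks agree:
\[
b(X^E)-2=\dim H^*(V')=b(X)-2.\qedhere
\]
\end{proof}

\end{document}
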